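\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremint}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\cA{\mathcal A}\def\cW{\mathcal W}\def\cO{\mathcal O}\def\cH{\mathcal H}
\def\cV{\mathcal V}\def\cQ{\mathcal Q}\def\cK{\mathcal K}
\def\bp{\mathbf p}\def\bh{\mathbf h}\def\bs{\mathbf s}\def\fp{\mathfrak p}
\def\wh{\widehat}\def\ol{\overline}
\def\CH{\wh{\rm CH}}\def\adeg{\wh{\deg}}\def\ch{{\rm ch}}
\def\hgt{{\rm ht}}\def\Fr{{\rm Fr}}\def\Ai{A_{\inf}}

\begin{document}
\title[Partial Hodge bundles and Artin $L$-functions]{Partial Hodge bundles, heights and Artin $L$-functions on abelian schemes of arbitrary signature}
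\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge bundle of an abelian scheme with multiplication by a CM field splits into eigenbundles. In signature $(r,s)$, the Schur classes of an eigenbundle with more than $s$ columns vanish in cohomology. Over any projective base, we compute the heights of all cycles for these classes in terms of logarithmic derivatives of Artin $L$-functions, up to rational multiples of logarithms of primes. This proves a numerical form of the Maillot--R\"ossler conjecture in the degrees $l\ge\max(2,r+s)$, for every signature and for non-abelian characters.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The Siegel functions of an elliptic curve have two uses. They produce norm compatible units, and through Kronecker's limit formula they express heights for the Hodge bundle by logarithmic derivatives of $L$-functions. Kings and R\"ossler \cite{KR} showed that on an abelian scheme the first role passes to the analytic torsion of the Poincar\'e bundle, which realises the polylogarithm in degree $0$.

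The second role is the subject of a conjecture of Maillot and R\"ossler \cite{MR1,MR2} on abelian schemes with multiplication by a number field $K$. They prove it with equivariant analytic torsion when $K/\Q$ is abelian. That method needs automorphisms of finite order, so it cannot tell apart two embeddings of $K$ that agree on the maximal abelian subfield. In this paper we separate all embeddings.

Let $K$ be a CM field, Galois over $\Q$ with group $G$. Let $S$ be a smooth projective variety over a large enough number field $k$. Let $A\to S$ be a polarised abelian scheme of relative dimension $g$ on which $K$ acts up to isogeny, with the Rosati involution inducing complex conjugation. (An action of any totally real or CM field $K_0$ is brought to this form by passing to $A\otimes_{K_0}K$.) The Hodge bundle is an orthogonal sum $\ol\omega=\bigoplus_\tau\ol\omega_\tau$ over the embeddings $\tau:K\to k$. Fix an embedding $\sigma$ and put
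\[
r={\rm rk}\,\omega_\sigma,\quad s={\rm rk}\,\omega_{\bar\sigma},\quad n=r+s=2g/[K:\Q],\quad
\ol H_\sigma=\ol\omega_\sigma\oplus\ol\omega_{\bar\sigma}^\vee .
\]
Thus $H_\sigma$ is the $\sigma$-part of the first Hodge cohomology of $A/S$.

Write $\bp_l$ for the power sums and $\bs_\nu$ for the Schur functions, and let $\cH_l=1+\frac12+\dots+\frac1l$. For $l\ge2$ define the cohomology class
\[
\mu_l=-\sum_{\chi}\frac{\chi(1)}{|G|}\Big(\frac{2}{\chi(1)}\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\cH_{l-1}\Big)
\sum_{\rho\in G}\chi(\rho)\,\bp_{l-1}(\omega_{\sigma\rho}),
\]
where $\chi$ runs over the irreducible characters of $G$ with the parity of $l$.

We write $x\equiv y$ if two arithmetic Chow classes have the same arithmetic intersection numbers modulo $\sum_p\Q\log p$; see Section \ref{not}. There is a real constant $\mu_1$ with $\wh c_1(\ol H_\sigma)\equiv a(\mu_1)$. Finally, let $\partial_l=l\,\partial/\partial\bp_l$, which acts on Schur functions by the Murnaghan--Nakayama rule.

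\begin{theoremint}\label{thA}
For every partition $\nu$ with $\nu_1>s$ we have
\[
\wh\bs_\nu(\ol\omega_\sigma)\equiv\sum_{l\ge1}a\big(\mu_l\cdot(\partial_l\bs_\nu)(\omega_\sigma)\big).
\]
\end{theoremint}

The theorem covers every polynomial of degree greater than $rs$ in the Chern classes of $\omega_\sigma$. It therefore gives the height, for the line bundle $\det\ol\omega_\sigma$, of \emph{every} subvariety of $S$ of dimension at least $rs$. For example, in signature $(2,2)$ it reads
\[
\wh c_1(\ol\omega_\sigma)^5\equiv a\big(5\mu_1\bs_{22}+4\mu_2\bs_{21}+\mu_3(\bs_2-\bs_{11})-4\mu_4\bs_1\big).
\]

The conjecture of Maillot and R\"ossler predicts, after inversion on $G$, that
\[
\wh\ch{}^{[l]}(\ol H_\sigma)\equiv a(\mu_l)/(l-1)!\qquad(l\ge2).\tag{${\rm MR}_l$}
\]
We divide $L'/L$ by $\chi(1)$. This changes nothing for Dirichlet characters, and in general it is the normalisation required by Yuan's formula \cite{Yu}.

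\begin{theoremint}\label{thB}
The formula ${\rm MR}_l$ holds for all $l\ge\max(2,n)$. If it holds for $2\le l\le\min(r,s)$, then it holds for all $l\ge 2$.
\end{theoremint}

The degree $n$ is the last one in which $\mu_l$ can be non-zero.

We recall the earlier work in degrees $l\ge2$. The trivial character and the Dirichlet characters are treated in \cite{Ko,MR1,MR2}. Arithmetic volumes of Hilbert modular surfaces and of orthogonal Shimura varieties over $\Q$ are computed in \cite{BBK,Ho}. For non-abelian fields, Yuan \cite{Yu} and Guo \cite{Guo} computed the arithmetic volumes of Shimura curves and of unitary ball quotients. Their formulae concern the whole Shimura variety, which is indefinite at a single place, and they involve only Dedekind zeta functions and their quadratic twists. Here the cycle and all signatures are arbitrary, and the irreducible Artin $L$-functions occur separately. Over function fields, formulae of a similar shape were proved for moduli of shtukas by Feng, Yun and Zhang \cite{FYZ}.

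Our results stop short of the full conjecture. They are numerical and hold modulo logarithms of primes. We do not evaluate $\mu_1$, which is the subject of Colmez's conjecture. When $\min(r,s)\ge2$, we obtain only relations among the degrees $2\le l<n$.

The proof goes as follows. The tautological line bundle $\xi$ on $\P(\omega_\sigma)$ is nef and satisfies $\xi^n=0$ in cohomology. If it had an arithmetically nef model, we would be in the case of equality of the arithmetic Hodge index theorem, and heights for $\xi$ would be proportional to degrees in dimension $n-1$. The natural model need not be nef modulo $p$. We correct it by a Hodge--Tate lattice, and the correction to the height turns out to be the local term at $p$ of $L'/L$. After correcting at all $p\le M$, the bundle is nef up to an error that disappears as $M\to\infty$. This proves Theorem \ref{thA} up to one constant. We find the constant by deforming $A$ to a family over a compact ball quotient, where it is given by analytic torsion.

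The idea that valuations of $p$-adic periods are the local terms of $L'/L$ is due to Colmez \cite{Co}, who used it in degree $1$. Modifications of the Hodge bundle by the Hodge--Tate map come from \cite{Sch,PS}. Our lower bound for heights is an instance of Bost's slope method \cite{Bo}.

\section{Notations}\label{not}

A \emph{variety} is smooth, projective and geometrically connected over $k$. Subvarieties may be singular. We enlarge $k$ whenever needed, and we view it as an arithmetic ring with all its complex embeddings. We write $\CH{}^*(S)$ for the arithmetic Chow ring with rational coefficients \cite{GS1}, and $a(\eta)$ for the class of a form $\eta$.

Let $\Lambda=\sum_p\Q\log p$. There is a degree map
\[
\adeg:\CH{}^{\dim S+1}(S)\to\R/\Lambda,\qquad \adeg\,a(\eta)=\frac1{2[k:\Q]}\int_{S(\C)}\eta .
\]
On classes coming from a regular projective model over $\cO_k$, it is the reduction of the usual real intersection number divided by $[k:\Q]$. Intersection numbers computed on an alteration are also divided by its degree.

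We write $x\equiv0$ if $\adeg(f^*x\cdot y)=0$ for all morphisms of varieties $f:S'\to S$ and all $y$ of complementary degree. These classes form an ideal, which is stable under pull-back and under push-forward from projective bundles. We use two further remarks.

\begin{itemize}
\item Let $x\in\CH{}^l(S)$ have zero curvature form. Then $\adeg(x\cdot(Z,g_Z))$ is the height $\hgt(x;Z)$, obtained by restricting $x$ to resolutions of the components of $Z$. So $x\equiv0$ if and only if $\hgt(x;Z)=0$ for all subvarieties $Z$ of dimension $l-1$.
\item Let $\eta$ be closed. Then $a(\eta)\cdot y$ depends only on the cohomology classes of $\eta$ and $y$. If $\eta$ is a rational polynomial in Chern classes and $c$ is a locally constant function on $S(\C)$ with mean value in $\Lambda$, then $a(c\eta)\equiv0$.
\end{itemize}

Symmetric functions are evaluated on Chern roots, and a hat denotes the arithmetic characteristic class \cite{GS2}. The complete symmetric functions are $\bh_m$. They satisfy
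\[
\sum_m\bh_mt^m=\exp\Big(\sum_{l\ge1}\bp_lt^l/l\Big),\qquad
\partial_l\bh_m=\bh_{m-l},\qquad \sum_{l\ge1}\bp_l\bh_{m-l}=m\bh_m .
\]
We let $\bp_0$ be the rank. If no bundle is named, the bundle is $\ol\omega_\sigma$.

The metric on $\omega$ is $\|\alpha\|^2=\frac1{2\pi}|\langle\alpha,\bar\alpha\rangle|$, where $\langle\,,\rangle$ is the $\Q$-valued polarisation form on Betti cohomology. We write $\P(E)$ for the bundle of rank one quotients of $E$, and $\xi$ for the universal quotient with its quotient metric. The same letter denotes its first Chern class, and $\wh\xi=\wh c_1(\ol\xi)$.

\section{The conjectural formula}

\subsection{Euler products}

The bundle $H_\tau$ is the graded bundle of a flat bundle, so $c(H_\tau)=1$ in cohomology. Hence every Chern root $x$ of $\omega_\tau$ satisfies $x^n=0$, and
\begin{equation}\label{coh}
\begin{gathered}
\bh_m(\omega_\sigma)=c_m(\omega_{\bar\sigma}),\qquad \bp_j(\omega_\tau)=0\quad(j\ge n),\\
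\bp_{l-1}(\omega_{\bar\tau})=(-1)^l\bp_{l-1}(\omega_\tau)\quad(l\ge2).
\end{gathered}
\end{equation}
For $l\ge2$ put
\[
\gamma_l=-\frac2{|G|}\sum_\chi\frac{L'(\bar\chi,l)}{L(\bar\chi,l)}\sum_{\rho\in G}\chi(\rho)\,\bp_{l-1}(\omega_{\sigma\rho}).
\]
Here $\chi$ runs over all irreducible characters. By \eqref{coh}, only those with the parity of $l$ contribute. For $l\ge1$ and a prime $p$ unramified in $K$, put
\[
\gamma_{l,p}=\frac{2\log p}{\#\{\fp\mid p\}}\sum_{\fp\mid p}\sum_{m\ge1}p^{-ml}\,\bp_{l-1}(\omega_{\sigma\Fr_\fp^m}),
\]
where $\Fr_\fp\in G$ is the arithmetic Frobenius.

\begin{lemma}\label{euler}
Let $l\ge2$, and let $N$ be divisible by the discriminant of $K$. Modulo $\Lambda$-linear combinations of the $\bp_{l-1}(\omega_\tau)$ we have
\[
\gamma_l=\sum_{p\nmid N}\gamma_{l,p},\qquad
\mu_l=(\cH_{l-1}-\kappa)\,\bp_{l-1}(\omega_\sigma)-\gamma_l,
\]
where $\kappa=2\log2\pi-2\Gamma'(1)$ does not depend on $l$.
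\end{lemma}

\begin{proof}
The first formula follows from the Euler product and the orthogonality relations. Each omitted prime contributes $\log p$ times series $\sum_mc_mp^{-ml}$ with periodic rational coefficients $c_m$, and such series are rational.

If $\chi$ has the parity of $l$ and conductor $f_\chi$, the functional equation gives
\[
\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\frac{L'(\bar\chi,l)}{L(\bar\chi,l)}=-\log f_\chi+\chi(1)\Big(\frac\kappa2-\cH_{l-1}\Big).
\]
Now $|G|^{-1}\sum_\chi\chi(1)\chi$ is the characteristic function of $1\in G$. Moreover $\sum_\chi\chi(\rho)\log f_\chi\in\Lambda$, because the characters of the Artin representations take integer values. This gives the second formula.
\end{proof}

\subsection{Degrees one and two}

\begin{lemma}\label{deg1}
The class $\wh c_1(\ol H_\sigma)$ has zero curvature, and $\wh c_1(\ol H_\sigma)\equiv a(\mu_1)$ for some $\mu_1\in\R$.
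\end{lemma}

\begin{proof}
The line bundle $\det H_\sigma$ carries the Gauss--Manin connection. Its metric is flat, since up to sign it is the determinant of the flat hermitian form given by the polarisation. The monodromy takes values in the units of $K$ of absolute value $1$ at all places, so it is finite. A power of $\det H_\sigma$ thus has a horizontal algebraic trivialisation, whose norm is locally constant.
\end{proof}

The only input from analytic torsion is the case $l=2$, $\chi=1$ of the conjecture.

\begin{theorem}[{\cite[\S3]{Ko}, \cite[\S7]{MR2}, using \cite{Tang}}]\label{torsion}
We have
\[
\wh\ch{}^{[2]}(\ol\omega\oplus\ol\omega^\vee)\equiv a\Big(-\Big(2\frac{\zeta'(-1)}{\zeta(-1)}+1\Big)c_1(\omega)\Big).
\]
\end{theorem}

It is enough to know this for principal polarisations. Indeed, a rational multiple of the polarisation becomes principal after a finite cover and an isogeny.

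\subsection{The defect}

Put $D_l=D_l(\sigma)=\wh\bp_l(\ol H_\sigma)/l-a(\mu_l)$ for $l\ge2$. Then ${\rm MR}_l$ says that $D_l\equiv0$. Define power series
\[
U=\exp\Big(\sum_{l\ge2}D_lt^l\Big),\qquad
P=\sum_j\wh c_j(\ol\omega_\sigma)(-t)^j,\qquad
Q=\sum_j\wh c_j(\ol\omega_{\bar\sigma})t^j .
\]
A subscript $j$ denotes the coefficient of $t^j$.

We have $D_l(\bar\sigma)=(-1)^lD_l(\sigma)$, and Theorem \ref{torsion} says that
\begin{equation}\label{sum}
\sum_\tau D_2(\tau)\equiv0 .
\end{equation}
The $D_l$ vanish in cohomology, so they annihilate $a(\eta)$ for closed $\eta$. With $\mu=\sum_{l\ge1}\mu_lt^l$, the definitions give $PQU\equiv1-a(\mu)$. Dividing by $P$ we find
\begin{equation}\label{QU}
(QU)_j\equiv\wh\bh_j-a\Big(\sum_{l\ge1}\mu_l\bh_{j-l}\Big).
\end{equation}
The main result is the following.

\begin{theorem}\label{main}
We have $(QU)_j\equiv0$ for all $j>s$.
\end{theorem}

Its proof occupies the next three sections. We first deduce the theorems of the introduction.

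\begin{proof}[Proof of Theorem \ref{thA}]
Expanding the Jacobi--Trudi determinant along its first row gives $\bs_\nu=\sum_{j>s}f_j\bh_j$, with symmetric functions $f_j$. By \eqref{QU} and Theorem \ref{main},
\[
\wh\bs_\nu\equiv a\Big(\sum_l\mu_l\sum_{j>s}f_j\bh_{j-l}\Big).
\]
The inner sum differs from $\partial_l\bs_\nu$ by $\sum_{j>s}(\partial_lf_j)\bh_j$, which vanishes in cohomology by \eqref{coh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
We compute modulo $\equiv$ and put $u=U-1$. Theorem \ref{main} for $\sigma$ and for $\bar\sigma$ shows that $uQ$ and $uP$ are polynomials of degree at most $s$ and $r$. Denoting $d/dt$ by a prime, we have
\[
\sum_llD_lt^{l-1}=u'/U=u'PQ=(uP)'Q-P'(uQ).
\]
The right side has degree at most $n-1$. Its coefficient of $t^{n-1}$ is
\[
r(uP)_rQ_s-rP_r(uQ)_s=r(uPQ)_n-r(uPQ)_n=0 .
\]
So $D_l=0$ for $l\ge n$.

If $D_l=0$ for $l\le s$, then $uQ$ is divisible by $t^{s+1}$. Hence $uQ=0$ and $u=0$. The same argument applies with $r$ and $P$.
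\end{proof}

\section{Hodge--Tate lattices}

In this section and the next, $W$ is a variety of dimension $n$ with a morphism to $\P(\omega_\sigma)$. We pull back $A$ and $\ol\xi$ to $W$ without changing notation.

\subsection{Models}\label{models}

We replace $A$ by an isogenous abelian scheme on which $\cO_K$ acts. After an alteration, $W$ has a regular projective model $\cW$ over $\cO_k$ on which $A$ extends to a semi-abelian scheme $\cA$; see \cite{FC,dJ}. Let $\ol\lambda=\det\ol\omega_\cA$.

Choose an integer $N$, divisible by twice the discriminant of $K$, such that over $\Z[1/N]$ the following holds:
\begin{itemize}
\item $\cA$ is an abelian scheme with $\cO_K$-action;
\item $\xi$ extends to a quotient line bundle of $\omega_\sigma$;
\item $\cA$ carries a symmetric, rigidified, relatively very ample line bundle $L$ of invertible degree.
\end{itemize}
These properties persist on alterations. All alterations of $\cW$ are taken regular and projective, which is possible by \cite{dJ}.

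\begin{lemma}\label{bad}
After an alteration, $\xi$ extends from $\cW[1/N]$ to a line bundle on $\cW$ which is nef on the fibres above the primes dividing $N$.
\end{lemma}

\begin{proof}
Let $p\mid N$. The assertion depends only on the generic fibre of the Hodge bundle. So we may assume that $A$ is principally polarised, with full level $p^j$ structure for a large $j$.

By \cite[\S1]{PS}, the Hodge--Tate map extends to the normalised toroidal compactification of the Siegel variety, and its cokernel is killed by $p^2$. After an alteration we thus have a map $(\cO/p^j)^{2g}\to\omega_\cA/p^j$. The preimage $\omega'\subset\omega_\cA$ of its image contains $p^2\omega_\cA$. Hence $\omega'/p$ is generated by global sections.

The image of $\omega'$ in $\xi[1/p]$ becomes a line bundle after a blow-up. This line bundle is generated by global sections on the fibre above $p$.
\end{proof}

We fix such an extension $\xi$.

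\subsection{The local formula}

\begin{proposition}\label{local}
Let $p\nmid N$. On an alteration of $\cW$ there is a Cartier divisor $F_p$, with $0\le F_p\le{\rm div}(\zeta_p-1)$, such that:
\begin{itemize}
\item[\rm(a)] $\xi(F_p)$ is nef on the fibre above $p$;
\item[\rm(b)] for every hermitian line bundle $\ol D$ on $\cW$ we have, in $\R$,
\[
(\wh\xi+F_p)^n\cdot\ol D-\wh\xi^{\,n}\cdot\ol D=\frac12\sum_{l=1}^n\gamma_{l,p}\cdot\xi^{n-l}\cdot D .
\]
\end{itemize}
The right side of {\rm(b)} is an intersection number on $W$.
\end{proposition}

We recall the facts from $p$-adic Hodge theory that enter the proof. Let $\cW^+$ be the normalisation of $\cW$ in an algebraic closure of its function field. Let $R$ be the $p$-adic completion of the ring of functions on an affine open subset of $\cW^+$. It is $p$-torsion free, and it is perfectoid by \cite[Lemma 3.10]{BMS}.

Let $\Ai=W(R^\flat)$, with Frobenius $\varphi$ and Fontaine's map $\theta:\Ai\to R$. Fix compatible roots of unity $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ and put
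\[
q=\varphi^{-1}([\epsilon]-1),\qquad d=\varphi(q)/q .
\]
Then $d$ generates $\ker\theta$, we have $d\equiv p\bmod q$, and $\theta(q)=\zeta_p-1$.

Dieudonn\'e theory over perfectoid rings \cite[Theorem 17.5.2]{SW}, \cite[\S4]{ALB} attaches to a $p$-divisible group $\mathcal G$ over $R$ a finite projective $\Ai$-module $\mathbf M(\mathcal G)$ with an injective map $\varphi^*\mathbf M(\mathcal G)\to\mathbf M(\mathcal G)$. The construction is contravariant and commutes with base change. It has the following properties.
\begin{itemize}
\item The rank of $\mathbf M(\mathcal G)$ is the height of $\mathcal G$.
\item The cokernel of $\varphi^*\mathbf M(\mathcal G)\to\mathbf M(\mathcal G)$ is killed by $d$. The choice of $d$ identifies it functorially with $\omega_{\mathcal G}$.
\item We have $\mathbf M(\Q_p/\Z_p)=(\Ai,\varphi)$, and the map $\epsilon:\Q_p/\Z_p\to\mu_{p^\infty}$ identifies $\mathbf M(\mu_{p^\infty})$ with $q\Ai$.
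\end{itemize}

We also use a standard property of Chern characters with supports \cite[\S2]{GS3}. Let $E\subset E'$ be hermitian bundles which agree outside the fibre above $p$. Then $\wh\ch(\ol E{}')-\wh\ch(\ol E)$ is the Chern character of $E'/E$ with supports in that fibre.

\begin{proof}[Proof of Proposition \ref{local}]
Finitely presented data on $\cW^+$ descend to an alteration of $\cW$, and all our constructions commute with base change. We use this without further comment.

\emph{Step 1: two lattices.}
Let $\mathcal G=\cA[p^\infty]$, and let $T$ be the Tate module of its geometric generic fibre. Torsion points of $\mathcal G$ and of its dual extend over the normal scheme $\cW^+$. This gives maps
\[
T\otimes\Q_p/\Z_p\to\mathcal G\to T\otimes\mu_{p^\infty}
\]
whose composite is $\epsilon$. Hence $\mathbf M=\mathbf M(\mathcal G)$ satisfies
\[
q\,T^\vee\otimes\Ai\subset\mathbf M\subset\varphi^{-1}(\mathbf M)\subset T^\vee\otimes\Ai .
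\]
Fix a basis of $T^\vee$ over $\cO_K\otimes\Z_p$. Reducing modulo $d$ and taking $\tau$-parts, we get projective modules
\[
(\zeta_p-1)R^n\subset E_\tau\subset E'_\tau\subset R^n .
\]
They are determined modulo $p$, so they define vector bundles on $\cW^+$, which are trivial away from $p$. We give them the standard metric.

Fix a prime $\fp\mid p$ of $K$, and work on the part of the fibre lying over $\fp$ through $\sigma$. There the Frobenius sends $\tau=\sigma\rho$ to $\phi\tau=\sigma\Fr_\fp\rho$. The lattices have two properties.
\begin{itemize}
\item[(i)] The quotient $E'_\tau/E_\tau$ is a vector bundle on the divisor of
\[
\varpi=\theta(\varphi^{-1}d)=(\zeta_p-1)/(\zeta_{p^2}-1),
\]
and its Frobenius pull-back is the restriction of $\omega_{\phi\tau}$. Indeed, $\varphi$ identifies $\varphi^{-1}(\mathbf M)/\mathbf M$ with $\mathbf M/\varphi(\mathbf M)=\omega_{\mathcal G}$. Note that $\varpi^p$ is $p$ times a unit.
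\item[(ii)] The lattice $E'_\tau$ contains $(\zeta_{p^2}-1)R^n$. The isomorphism
\[
R/(\zeta_{p^2}-1)\to R/(\zeta_p-1),\qquad x\mapsto x^p,
\]
applied to the coordinates, carries the image of $E'_\tau$ onto that of $E_{\phi\tau}$. Indeed, this isomorphism is $\varphi:\Ai/(p,\varphi^{-1}q)\to\Ai/(p,q)$.
\end{itemize}

\emph{Step 2: the Chern classes of $E_\sigma$.}
After a blow-up, the standard flag of $\cO^n$ induces a flag of subbundles on every $E_\tau$. Its graded pieces are $\cO(-V_{i,\tau})$, where $0\le V_{i,\tau}\le{\rm div}(\zeta_p-1)$.

By (ii), the $i$-th graded piece of $E'_\tau$ is locally generated by $\zeta_{p^2}-1$ and by a $p$-th root of an equation of $V_{i,\phi\tau}$. This root divides $\zeta_{p^2}-1$, by normality. So the graded piece is $\cO(-V_{i,\phi\tau}/p)$.

Let $e_{l,\tau}=-\frac1l\sum_i(-V_{i,\tau})^l$ be the part above $\fp$ of the vertical class $-\wh\bp_l(\ol E_\tau)/l$. The corresponding class for $E'_\tau$ is then $p^{-l}e_{l,\phi\tau}$.

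The divisor of $\varpi$ has trivial normal bundle. Its cycle is $\frac1p[\fp]$, where $[\fp]$ is the fibre over $\fp$. Frobenius pull-back multiplies $\bp_{l-1}$ by $p^{l-1}$. So (i) and Riemann--Roch for this divisor give
\[
e_{l,\tau}-p^{-l}e_{l,\phi\tau}=p^{-l}\,\bp_{l-1}(\omega_{\phi\tau})\cap[\fp]
\]
in every intersection number with arithmetic Chern classes. Since $\phi$ has finite order, this system has the unique solution
\[
e_{l,\tau}=\sum_{m\ge1}p^{-ml}\,\bp_{l-1}(\omega_{\phi^m\tau})\cap[\fp].
\]
By flatness, Chern numbers on $[\fp]$ agree with those on the generic fibre. They are counted with the weight $\log{\rm N}\fp/[K:\Q]=\log p/\#\{\fp\mid p\}$. Summing over $\fp$, we see that $-\wh\bp_l(\ol E_\sigma)/l$ has the same real intersection numbers as $a(\gamma_{l,p})$. In particular, a product of two such classes contributes zero. Therefore
\begin{equation}\label{cE}
\wh c_n(\ol E{}_\sigma^\vee\otimes\ol\xi)\cdot\ol D=\wh\xi^{\,n}\cdot\ol D+\frac12\sum_{l=1}^n\gamma_{l,p}\cdot\xi^{n-l}\cdot D .
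\end{equation}

\emph{Step 3: the line bundle.}
Over the completions $R$ there are compatible surjections $E_\sigma\to\omega_\sigma\to\xi$. Let $\xi'$ be the image of $R^n$ in $\xi[1/p]$. It lies between $\xi$ and $(\zeta_p-1)^{-1}\xi$, so it descends to an alteration. After a blow-up it is a line bundle $\xi(F_p)$. Modulo $p$ it is generated by $n$ global sections, which proves (a).

Over each $R$, the two surjections $E_\sigma\to\xi$ and $R^n\to\xi'$ have exact Koszul complexes, and the first is a subcomplex of the second. So the quotients
\[
C_j=\big(\textstyle\bigwedge^j\cO^n\otimes\xi'^{\,n-j}\big)\big/\big(\bigwedge^jE_\sigma\otimes\xi^{n-j}\big)
\]
form an exact complex. Its terms are killed by a power of $p$. It is therefore an acyclic perfect complex on $\cW^+$, and it descends to one on an alteration. Thus $\sum_j(-1)^j[C_j]=0$ in $K$-theory with supports.

The part of degree $n$ of the Chern character of this relation reads
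\[
(\wh\xi+F_p)^n=\wh c_n(\ol E{}_\sigma^\vee\otimes\ol\xi).
\]
Together with \eqref{cE}, this proves (b).
\end{proof}

\section{Positivity}

\subsection{Jets of theta functions}

For $y\in W(\ol\Q)$, we write $\hgt_\xi(y)$ and $\hgt_\lambda(y)$ for the real heights defined by $\ol\xi$ and $\ol\lambda$ on $\cW$.

\begin{lemma}\label{jets}
There is a constant $C$ such that for every integer $M\ge2$:
\begin{itemize}
\item[\rm(a)] $M\xi+\lambda$ is nef on the fibre above $p$ whenever $p>M$ and $p\nmid N$;
\item[\rm(b)] $M\,\hgt_\xi(y)+\hgt_\lambda(y)\ge-CM\log M$ for all $y\in W(\ol\Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Pull back to a smooth projective curve mapping to the geometric fibre, and let $\cV$ be the direct image of $L^M$. Its slope is $-\frac12\deg\lambda$, by the key formula \cite[I.5.1]{FC}. It is semistable: after an \'etale cover, its Harder--Narasimhan filtration is stable under the theta group, which acts irreducibly on the fibres.

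Since $M!$ is invertible, the truncated exponential identifies the $M$-th infinitesimal neighbourhoods of zero in ${\rm Lie}\,\cA$ and in $\cA$. The line $\xi^{-1}\subset{\rm Lie}\,\cA$ thus defines a finite flat subscheme of $\cA$. As $L^M$ separates $M$-jets, restriction to this subscheme gives a quotient of $\cV$ with graded pieces $\xi^0,\dots,\xi^M$. Hence $\frac M2\deg\xi\ge-\frac12\deg\lambda$.

(b) Let $\ol\cV$ be the lattice of sections of $L^M$ on a Moret-Bailly model of $A_y$, with the $L^2$-norm. By \cite[\S4]{Bo}, it is semistable of slope
\[
-\tfrac12h_{\rm Fal}(A_y)+\tfrac14\log{\rm rk}\,\cV+O(1).
\]
Here $h_{\rm Fal}(A_y)=\hgt_\lambda(y)+O(1)$.

Filter $\cV$ by the order of vanishing along the one-parameter subgroup with tangent line $\xi_y^{-1}$. For $0\le j\le M$, the $j$-th graded piece has rank one and injects into $\xi_y^j$. This map is $1/j!$ times the $j$-th power of an invariant derivation. So at a finite place its norm is at most $|j!|^{-1}$, provided $\xi_y$ carries the quotient lattice of $\omega_\cA$. Using that lattice changes $\hgt_\xi$ by $O(1)$. At an infinite place the norm is $e^{O(M)}$, by Cauchy's inequalities and the compactness of $A(\C)$.

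The quotient of $\cV$ formed by these $M+1$ pieces has slope at least that of $\cV$. Therefore
\[
-\tfrac12\hgt_\lambda(y)\le\tfrac M2\hgt_\xi(y)+O(M\log M).\qedhere
\]
\end{proof}

\subsection{An application of the Hodge index theorem}

On $\P(\omega_\sigma)$ define
\[
\Xi=\wh\xi^{\,n}-\wh c_1(\ol H_\sigma)\,\wh\xi^{\,n-1}+\sum_{l=2}^na(\gamma_l\,\xi^{n-l}).
\]
The curvature of $\ol\xi$ is semi-positive, by Griffiths' theorem, and $\xi^n=0$ in cohomology. So the $n$-th power of the curvature form vanishes, and $\Xi$ has zero curvature.

A hermitian $\Q$-line bundle is called \emph{nef} if its curvature is semi-positive, it is nef on all fibres, and all algebraic points have non-negative height. Intersection numbers of nef bundles are non-negative \cite{Zh}.

We need the arithmetic Hodge index theorem \cite[Theorem 1.3]{YZ} in the following form. Let $\ol\Theta$ be nef, with $\Theta$ big on the $n$-dimensional generic fibre. Then the bilinear form
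\[
\langle\ol X,\ol Y\rangle=\ol\Theta{}^{n-1}\cdot\ol X\cdot\ol Y
\]
is negative semi-definite on the hermitian $\Q$-line bundles $\ol X$ with $\Theta^{n-1}\cdot X=0$.

\begin{proposition}\label{index}
Suppose that $\xi^{n-1}$ is not numerically trivial on $W$. Let $D$ be a divisor on $W$ with $\xi^{n-1}\cdot D=0$. Then $\hgt(\Xi;D)=0$ in $\R/\Lambda$.
\end{proposition}

\begin{proof}
Choose $\cW$ and $\xi$ as in Section \ref{models}, and extend $\cO(D)$ to a hermitian line bundle $\ol D$. Choose a nef $\ol B$ on $\cW$ such that $B$ is ample and $\ol B-\ol\lambda$ is nef. Since $\xi$ is nef on $W$, the hypothesis gives $\xi^{n-1}\cdot B>0$.

For $M\ge2$, define on a suitable alteration
\[
\ol\xi_M=\ol\xi+\sum_{p\le M,\ p\nmid N}F_p,\qquad
\ol\Theta=\ol\xi_M+\frac1M\ol B+a(2C\log M).
\]
Then $\ol\Theta$ is nef. For the fibres above $p\mid N$ this is Lemma \ref{bad}. For the other $p\le M$ it is Proposition \ref{local}(a), and for the remaining $p$ it is Lemma \ref{jets}(a). For heights it is Lemma \ref{jets}(b), since the $F_p$ are effective. Moreover, $\Theta$ is big.

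Every arithmetic intersection number of $\ol\xi_M$, $\ol\xi$, $\ol B$ and $\ol D$ is $O(\log M)$. To see this, replace the factors $\ol\xi_M$ by $\ol\xi$ one at a time. Each replacement changes the number by intersection numbers on the divisors $F_p\le\frac1{p-1}{\rm div}(p)$. On the fibre above such a $p$, every other factor is a difference of nef line bundles whose generic fibres do not depend on $M$ or $p$. So the change is
\[
O\Big(\sum_{p\le M}\frac{\log p}{p-1}\Big)=O(\log M).
\]

On the generic fibre we have $\xi^n=0$ and $\xi^{n-1}\cdot D=0$. Hence
\[
\alpha=\frac{\Theta^n}{\Theta^{n-1}\cdot B}=O(1/M),\qquad
\beta=\frac{\Theta^{n-1}\cdot D}{\Theta^{n-1}\cdot B}=O(1/M).
\]
The index theorem applies to $\ol X=\ol\Theta-\alpha\ol B$ and $\ol Y=\ol D-\beta\ol B$. Since $\ol\Theta{}^{n+1}\ge0$, we get
\[
0\ge\langle\ol X,\ol X\rangle\ge-O(M^{-1}\log M),\qquad\langle\ol Y,\ol Y\rangle=O(\log M).
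\]
The Cauchy--Schwarz inequality gives $\langle\ol X,\ol Y\rangle=O(M^{-1/2}\log M)$.

On the other hand, using $\xi^{n-1}\cdot D=0$ again,
\[
\langle\ol X,\ol Y\rangle=\ol\xi{}_M^{\,n}\cdot\ol D+O(M^{-1}\log M).
\]
So $\ol\xi{}_M^{\,n}\cdot\ol D$ tends to $0$ as $M\to\infty$.

The $F_p$ are pairwise disjoint, so their contributions add up. They are given by Proposition \ref{local}(b). The terms with $l=1$ vanish, and the other terms have convergent sums. In the limit,
\[
\wh\xi^{\,n}\cdot\ol D+\frac12\sum_{l=2}^n\sum_{p\nmid N}\gamma_{l,p}\cdot\xi^{n-l}\cdot D=0 .
\]
By Lemmata \ref{euler} and \ref{deg1}, the left side reduces to $\hgt(\Xi;D)$ modulo $\Lambda$.
\end{proof}

\begin{corollary}\label{rigid}
Suppose that $r\ge1$ and that $\bh_s(\omega_\sigma)$ is not numerically trivial on $S$. Then there is a $c\in\R$ such that
\begin{equation}\label{const}
\Xi\equiv a(c\,\xi^{n-1})\quad\text{on }\P(\omega_\sigma).
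\end{equation}
\end{corollary}

\begin{proof}
The push-forward of $\xi^{n-1}$ to $S$ is $\bh_s$. So there is a subvariety $Y_1$ of dimension $n-1$ with $\xi^{n-1}\cdot Y_1>0$. Choose $c$ so that both sides of \eqref{const} give $Y_1$ the same height.

Let $Y_2\ne Y_1$ be another subvariety of dimension $n-1$. By Bertini's theorem, both lie on an irreducible subvariety of dimension $n$. Let $W$ be a resolution of it, and let $Z_i$ be a prime divisor on $W$ mapping onto $Y_i$. Proposition \ref{index}, applied to
\[
D=(\xi^{n-1}\cdot Z_1)Z_2-(\xi^{n-1}\cdot Z_2)Z_1,
\]
shows that both sides of \eqref{const} give $Y_2$ the same height.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Comparison with the Grassmannian}

\begin{lemma}\label{push}
Let $r\ge1$. There is a real number $c_{r,s}$, depending only on $r$ and $s$, such that \eqref{const} implies
\[
(QU)_{s+1}\equiv a\big((c-c_{r,s})\bh_s\big),\qquad (QU)_j\equiv0\quad(j>s+1).
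\]
\end{lemma}

\begin{proof}
Let $\ol E$ be a hermitian bundle of rank $r$, and let $\pi$ be the projection of $\P(E)$ to the base. By Mourougane \cite{Mo},
\begin{equation}\label{mour}
\pi_*\wh\xi^{\,m+r}=\wh\bh_{m+1}(\ol E)+a(R_m(\ol E)),
\end{equation}
where $R_m$ is a universal polynomial in the Chern forms, depending only on $r$ and $m$.

We evaluate $R_m$ for $m\ge s$ on the Grassmannian over $\Z$. Let
\[
0\to\cK\to\cO^n\to\cQ\to0
\]
be its tautological sequence, with ${\rm rk}\,\cQ=r$. On $\P(\cQ)$ the bundle $\ol\xi$ is pulled back from $\P^{n-1}$. So $\wh\xi^{\,n}=a(c_0\xi^{n-1})$ for a constant $c_0$. The Bott--Chern forms of the tautological sequence are known \cite{GS2,Tam}:
\[
\wh\bp_l(\ol\cK\oplus\ol\cQ)=a\big(l\,\cH_{l-1}\,\bp_{l-1}(\cQ)\big).
\]
Since $\cK$ has rank $s$, it follows as in \eqref{QU} that
\[
\wh\bh_{m+1}(\ol\cQ)=a\Big(\sum_{l\ge2}\cH_{l-1}\bp_{l-1}(\cQ)\bh_{m+1-l}(\cQ)\Big)\qquad(m\ge s).
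\]
Substitute this in \eqref{mour} and pair with Schubert classes. We obtain
\begin{equation}\label{Rm}
R_m=c_0\bh_m-\sum_{l\ge2}\cH_{l-1}\bp_{l-1}\bh_{m+1-l}\qquad(m\ge s)
\end{equation}
for $\cQ$, in the real cohomology of the Grassmannian. That ring is defined by the relation $c(\cK)c(\cQ)=1$. As $c(H_\sigma)=1$, formula \eqref{Rm} also holds for $\omega_\sigma$ in the cohomology of $S$.

Now multiply \eqref{const} by $\wh\xi^{\,m-s}$ and push forward to $S$. Since $\gamma_l=0$ for $l>n$, formulae \eqref{mour} and \eqref{Rm} give
\[
\wh\bh_{m+1}\equiv a\Big((\mu_1+c-c_0)\bh_m+\sum_{l\ge2}(\cH_{l-1}\bp_{l-1}-\gamma_l)\bh_{m+1-l}\Big).
\]
By Lemma \ref{euler}, formula \eqref{QU} and the identity $\sum_{l\ge2}\bp_{l-1}\bh_{m+1-l}=m\bh_m$, this says that
\[
(QU)_{m+1}\equiv a\big((c-c_0+\kappa m)\bh_m\big).
\]
As $\bh_m=0$ for $m>s$, we may take $c_{r,s}=c_0-\kappa s$.
\end{proof}

\subsection{Ball quotients}

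\begin{lemma}\label{definite}
If $r=0$ or $s=0$, then $U\equiv1$.
\end{lemma}

\begin{proof}
Exchanging $\sigma$ and $\bar\sigma$ if necessary, we may assume that $s=0$. Then $\bh_s=1$ and $Q=1$. Since $U_1=0$, the claim follows from Corollary \ref{rigid} and Lemma \ref{push}.
\end{proof}

\begin{lemma}\label{ball}
Suppose that $r=1$, $s\ge1$, $\dim S\ge1$, and that $\omega_\sigma$ is ample. Suppose also that for every $\tau\ne\sigma,\bar\sigma$, one of $\omega_\tau$ and $\omega_{\bar\tau}$ is zero. Then $U\equiv1$.
\end{lemma}

\begin{proof}
By Lemma \ref{definite}, we have $D_2(\tau)\equiv0$ for $\tau\ne\sigma,\bar\sigma$. So \eqref{sum} gives $D_2(\sigma)=D_2(\bar\sigma)\equiv0$.

The class $\bh_1(\omega_{\bar\sigma})=c_1(\omega_\sigma)$ is ample. Hence Corollary \ref{rigid} and Lemma \ref{push} apply to $\bar\sigma$, and they give $(PU)_j\equiv0$ for $j>2$. Since $P$ has degree at most $1$, we also have $(PU)_2=D_2\equiv0$ and $(PU)_1=P_1$. Thus $PU\equiv P$.
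\end{proof}

\subsection{The deformation argument}

By Lemma \ref{definite} we may assume that $s\ge1$. We make three further reductions.

First, we may assume that $[K:\Q]\ge6$. Indeed, we may pass to $A\otimes_KK'$ for a larger Galois CM field $K'$. This rescales the metrics on the $\omega_\tau$ by algebraic constants, which is invisible modulo $\equiv$. It does not change the $\mu_l$ with $l\ge2$, because characters that do not factor through $G$ contribute zero.

Second, choose a CM type $\Phi$ containing $\sigma$. We may multiply $A$ by a power of a constant abelian variety whose Hodge bundle has type $\Phi$. This changes neither $s$ nor $Q$ nor $U$. So we may assume that ${\rm rk}\,\omega_\tau\ge s+1$ for all $\tau\in\Phi$.

Third, after an isogeny and a finite \'etale cover, $A$ is pulled back from a geometrically connected component $X$ of a fine moduli scheme of polarised abelian varieties with $\cO_K$-action.

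The quasi-projective variety $X$ is an arithmetic quotient of the symmetric domain of the unitary group of a hermitian space $V$ of dimension $n$ over $K$. The boundary of its Baily--Borel compactification $X^*$ is empty or has codimension
\[
\tfrac12[K:\Q](n-1)>n .
\]

By weak approximation, $V$ has a subspace $V_1$ of dimension $s+1$ with signature $(1,s)$ at $\sigma$ and $(s+1,0)$ at the other elements of $\Phi$. Write $V_1^\perp$ as an orthogonal sum of lines. This decomposition defines a morphism $X_1\to X$ from a smooth ball quotient $X_1$ of dimension $s$. It is projective because $V_1$ is anisotropic.

Over $X_1$, the universal abelian scheme is isogenous to the orthogonal product of a constant abelian variety and a family $A_1$ of signature $(1,s)$ at $\sigma$. The ample class $c_1(\omega_{A_1})$ equals $2c_1(\omega_{A_1,\sigma})$, so Lemma \ref{ball} applies to $A_1$. For the universal abelian scheme it follows that
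\begin{equation}\label{X1}
U\equiv1\ \text{ on }X_1,\qquad \bh_s(\omega_\sigma)\cdot X_1>0 .
\end{equation}

We claim that \eqref{const} holds over $S$ with $c=c_{r,s}$. Let $Y\subset\P(\omega_\sigma)$ be a subvariety of dimension $n-1$. Let $Z\subset X$ be the union of the images of $Y$ and $X_1$. It is complete, of dimension at most $n-1$.

There is a complete irreducible subvariety $T\subset X$ containing $Z$. If $\dim X\le n$, the boundary is empty and we take $T=X$. Otherwise, we cut $X^*$ by $\dim X-n$ general hypersurfaces of large degree through $Z$. The intersection is irreducible by Bertini's theorem, and it misses the boundary.

Let $\widetilde T$ be a resolution of $T$. Every subvariety of $T$, or of $\P(\omega_\sigma|_T)$, is the generically finite image of a subvariety over $\widetilde T$. So by \eqref{X1}, the class $\bh_s$ is not numerically trivial on $\widetilde T$. Corollary \ref{rigid} then gives a constant $c$ for which \eqref{const} holds over $\widetilde T$.

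The class $\Xi$ commutes with base change. Hence \eqref{const} holds over $X_1$ with the same $c$, and its two sides give $Y$ the same height. Lemma \ref{push} and \eqref{X1} now give
\[
a\big((c-c_{r,s})\bh_s\big)\equiv(QU)_{s+1}\equiv Q_{s+1}=0\quad\text{on }X_1 .
\]
Taking degrees, we find that $c-c_{r,s}\in\Lambda$. Since $Y$ was arbitrary, the claim follows.

Finally, Lemma \ref{push} over $S$ gives $(QU)_j\equiv0$ for all $j>s$. This proves Theorem \ref{main}. \qed

\end{document}
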